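\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\Q{{\mathbf Q}}
\newcommand\Z{{\mathbf Z}}
\newcommand\R{{\mathbf R}}
\newcommand\C{{\mathbf C}}
\newcommand\A{{\mathbf A}}
\newcommand\dd{{\mathbf d}}
\newcommand\cA{{\mathcal A}}
\newcommand\oA{{\overline{\mathcal A}}}
\newcommand\cE{{\mathcal E}}
\newcommand\cL{{\mathcal L}}
\newcommand\cM{{\mathcal M}}
\newcommand\cN{{\mathcal N}}
\newcommand\fD{{\mathfrak D}}
\newcommand\fH{{\mathfrak H}}
\newcommand\fI{{\mathfrak I}}
\newcommand\fp{{\mathfrak p}}
\newcommand\Hom{\operatorname{Hom}}
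\newcommand\Ext{\operatorname{Ext}}
\newcommand\Kos{\operatorname{Kos}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\SO{\mathrm{SO}}
\newcommand\OO{\mathrm{O}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\tp{{}^t\!}

\begin{document}
\title[Beilinson's conjecture in rank two]
{On Beilinson's conjecture in rank two for Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ and $g$ be newforms of weight two and trivial character which are not twists of each other, and let $n\geq3$ be odd. We construct extensions of $\Q(0)$ by $M_f\otimes M_g(n)$ in the category of Nori motives over $\Q$, and we compute the action of the infinite Frobenius on them. Their regulators span the Deligne cohomology, which has rank two. We obtain $L(f\otimes g,n)$ as the regulator determinant of an element in the exterior square of the extension group, as Beilinson's conjecture predicts.
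\end{abstract}

\section{Introduction}

Let $f$ and $g$ be distinct newforms of weight two, and let $M=M_f\otimes M_g$ be the tensor product of their motives. Beilinson's conjecture describes the value $L(f\otimes g,n)$ at an integer $n\geq2$ in terms of extensions
\begin{equation}\label{ext}
0\to M(n)\to\cE\to\Q(0)\to0
\end{equation}
of mixed motives over $\Q$. The regulator of (\ref{ext}) is the off-diagonal block of the infinite Frobenius on the de Rham realization of $\cE$. For $n=2$ the regulators lie in a line. For $n\geq3$ they lie in a plane, and the $L$-value should be a $2\times2$ determinant. In this paper we construct such extensions and prove a determinant formula for every odd $n\geq 3$.

The case $n=2$ is a theorem of Beilinson \cite{Bei}. It was extended to higher weights in \cite{BC,KLZ}, in the range where the rank is one. Sakugawa \cite{Sak} recovered the value at $n=2$ from the infinite Frobenius on the fundamental group of $Y_0(N)$. Brown \cite[Introduction]{Bro} conjectured that, in level one, the extensions of the rank two range occur in the relative completion of $\SL_2(\Z)$, and he proposed this as an approach to Beilinson's conjecture. A'Campo, Bekki and Horawa \cite{ABH} recently studied another rank two problem, at the near-central point. For $n\geq3$ we know of no earlier case with $f,g$ not twists of each other, except when both have complex multiplication by the same field \cite{Den}.

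Our main result is Theorem~\ref{main}. We state it here for elliptic curves.

\begin{theorem}\label{thm1}
Let $A$ and $A'$ be elliptic curves over $\Q$ which are not isogenous over $\overline\Q$. Put $M=H^1(A)\otimes H^1(A')$, and let $n\geq3$ be odd. Then the regulator
\[
r\colon\Ext^1(\Q(0),M(n))\to (2\pi i)^{n-1}M_{\mathrm B}^+\otimes\R\cong\R^2
\]
on extensions of Nori motives over $\Q$ has image spanning $\R^2$. Moreover, there are finitely many extensions $\xi_k,\xi_k'$ such that
\[
\sum_k\det\bigl(r(\xi_k),r(\xi_k')\bigr)=(2\pi i)^{6-4n}L(M,n).
\]
The determinants are taken in a $\Q$-basis of $(2\pi i)^{n-1}M_{\mathrm B}^+$.
\end{theorem}

The first assertion is the lower bound in Beilinson's conjecture. The second is his formula for the $L$-value, for one element of $\bigwedge^2\Ext^1$. Thus his formula for a basis of $\Ext^1$ follows from the conjectural upper bound $\dim\Ext^1\leq2$. The following consequence is unconditional.

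\begin{corollary}\label{cor1}
For odd $n\geq3$, the number $L(M,n)$ lies in the ring generated by $1/\pi$ and the periods of Kontsevich and Zagier.
\end{corollary}

The theorem has the following limits. Our classes are extensions of Nori motives, as in \cite{Sak}, and we do not lift them to higher Chow groups. We do not show that the sum can be reduced to one term. We do not treat even $n$ or higher weights. Our extensions do not come from a fundamental group, so Brown's conjecture itself remains open.

Let us describe the method. A product of two modular curves is a Shimura variety for $\SO(2,2)$. Adding even unimodular lattices embeds it in many ways in larger orthogonal Shimura varieties, and we form the Koszul complex of these embeddings. Special cycles of codimension $n$ on the large varieties then produce extensions (\ref{ext}). These are indexed by the dual of the coherent cohomology group $H^{2n-3}(\omega^2)$ of a Siegel modular variety of genus $n$, and their regulators are periods of two theta lifts in this group. For odd $n$, the interior part of the group carries a rational \emph{alternating} form. Its value on the two theta lifts is, on the one hand, a regulator determinant. On the other hand, Rallis's inner product formula shows that it is the $L$-value.

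Several ingredients are borrowed. Adding definite lattices is the embedding trick of \cite{Bor,YZZ,Ku19,HM}, used there to prove the modularity of special cycles. The Kudla--Millson form was related to Mathai--Quillen forms by Garcia \cite{Gar}. A link between regulators and coherent cohomology of Siegel threefolds is conjectured in \cite{HP}. We also rely on the theorem of Bergeron, Li, Millson and Moeglin \cite{BLMM}, whose proof uses Arthur's classification.

The paper is organized as follows. In Section 2, we recall regulators and state the main theorem. In Section 3, we introduce the tower of Shimura varieties. In Section 4, we generalize the Kudla--Millson form and study it near the boundary of the Siegel variety. In Section 5, we construct the extensions and prove the regulator formula. In Section 6, we define the alternating form. In Section 7, we compute the local zeta integrals and finish the proof.

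\subsection*{Notation}
Throughout, $i=\sqrt{-1}$, the integer $n\geq3$ is odd, and
\[
m=2n-3,\qquad d=n(n+1)/2.
\]
Tuples $x=(x_a)$ in a quadratic space are columns, and $Q(x)$ is the matrix $\frac12(x_a,x_b)$. On the Siegel upper half space $\fH_n$ we put $y=\operatorname{Im}\tau$, and $J=J(\gamma,\tau)\in\GL_n(\C)$ is the usual factor of automorphy. The complex of smooth forms on $X$ is $A^\bullet(X)$, and $F^kA^\bullet(X)$ consists of the forms of holomorphic degree at least $k$. On a finite quotient we use invariant forms.

\section{Regulators of mixed motives}

We work in the category of Nori motives over $\Q$ with rational coefficients \cite{HMS}. Its Betti realization is exact and faithful. It carries a mixed Hodge structure, an infinite Frobenius $\varphi_\infty$, and a comparison with a de Rham realization over $\Q$. We use two further properties. First, a bounded complex of varieties, whose differentials are $\Q$-linear combinations of morphisms, has cohomology motives. They are functorial, have long exact sequences, and realize to the usual mixed Hodge structures \cite[\S9.1, \S10.1]{HMS}. Second, the class of a cycle of codimension $a$ defined over $\Q$ comes from a morphism with source $\Q(-a)$.

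Let $f$ and $g$ be normalized newforms of weight two and trivial character, of levels $N_f$ and $N_g$. We assume that $g$ is not a twist of $f$ by a Dirichlet character. Put
\[
N=N_fN_g,\qquad Y=Y_0(N_f)\times Y_0(N_g).
\]
Let $E$ be the totally real field generated by the coefficients of $f$ and $g$. By the Manin--Drinfeld theorem, $M=M_f\otimes_EM_g$ is a direct summand of $H^2(Y)\otimes E$, cut out by Hecke operators. Choose $\varphi_\infty$-eigenvectors $e_f^\pm\in M_{f,\mathrm B}$ with cup product one, and likewise $e_g^\pm$. Then $e_f^+e_g^+$ and $e_f^-e_g^-$ form a basis of $M_{\mathrm B}^+$.

Since $F^0M(n)_{\mathrm{dR}}=0$, the element $1\in\Q(0)$ has a unique lift $e_F\in F^0\cE_{\mathrm{dR}}$ in any extension (\ref{ext}). As in \cite[\S5.1]{Sak}, the regulator is
\[
r(\cE)=(\varphi_\infty-1)e_F\ \in\ \mathcal D:=(2\pi i)^{n-1}M_{\mathrm B}^+\otimes\R .
\]
Note that $\varphi_\infty e_F$ is the unique lift of $1$ in $\overline F{}^0$. The Deligne cohomology $\mathcal D$ is free of rank two over $E\otimes\R$, and its determinant is generated by
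\[
\mathbf b=(2\pi i)^{2n-2}\,e_f^+e_g^+\wedge e_f^-e_g^-.
\]
We regard $L(f\otimes g,n)$ as the element of $E\otimes\R$ whose component at a real place $v$ is $L(f^v\otimes g^v,n)$. Its Euler product converges, so it is invertible. Each Euler factor lies in $E^\times$.

\begin{theorem}\label{main}
For every odd $n\geq3$, there exists $z\in\bigwedge^2_E\Ext^1(\Q(0),M(n))$ such that
\[
(\textstyle\bigwedge^2r)(z)=(2\pi i)^{6-4n}L(f\otimes g,n)\,\mathbf b .
\]
In particular, the image of $r$ spans $\mathcal D$ over $\R$.
\end{theorem}

Theorem~\ref{thm1} follows by modularity and Faltings's isogeny theorem. Corollary~\ref{cor1} follows because the Betti coordinates of $e_F$ are periods of $\cE$.

\begin{remark}
Since $\det M\cong E(-4)$, the element $(2\pi i)^{6-4n}\mathbf b$ generates the rational structure $\det M_{\mathrm{dR}}\otimes\det(M(n)_{\mathrm B}^+)^{-1}$ of $\det\mathcal D$. So the normalization is that of Beilinson's conjecture \cite[(6.1)]{Nek}. The conjecture also asks for integral classes. In the $\ell$-adic realization this is automatic for weight reasons, unless $n=3$ and both forms are special at a common prime. We do not prove integrality in that case.
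\end{remark}

\section{A tower of orthogonal Shimura varieties}

In this section, we map a cover of $Y$ to larger Shimura varieties and determine their cohomology in low degrees.

\subsection{The definition}
Let $V=M_2(\Q)$ with $Q=\det$. The group $H=\SO(V)$ consists of the maps $x\mapsto g_1xg_2^{-1}$ with $\det g_1=\det g_2$. Let $K\subset H(\A_{\mathrm f})$ be the subgroup defined by $K_0(N_f)\times K_0(N_g)$. The Shimura variety of level $K$ is $Y$.

Fix a $K$-invariant $\Q$-valued Schwartz function $\psi$ on $V(\A_{\mathrm f})^n$. Choose an even lattice $L\subset V$ such that $\psi$ comes from a function on $(L^\vee/L)^n$. Let $X_0\to Y$ be the finite cover given by an open subgroup of $K$ which preserves $L$ and acts trivially on $L^\vee/L$. It is an affine surface over $\Q$.

Let $\Lambda_0,\dots,\Lambda_h$ be the positive definite even unimodular lattices of rank $8l$. Write $\theta_b^{(a)}$ for the theta series of $\Lambda_b$ in genus $a$, and put $\theta_b=\theta_b^{(n)}$. For large $l$, the $\theta_b$ span the modular forms of weight $4l$ for $\Sp_{2n}(\Z)$ \cite{Boc}. Hence we may fix $l\geq n$ such that they have no common zero on the Satake compactification.

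For $j\geq1$, put $L_j=L\oplus E_8^{lj}$. Let $\mathbb D_j$ be the space of isotropic lines $\C\ell\subset L_j\otimes\C$ with $(\ell,\bar\ell)<0$, and let $\cL$ be its tautological bundle. Let $\widetilde\OO(L_j)$ be the group of isometries acting trivially on $L_j^\vee/L_j=L^\vee/L$, and put
\[
X_j=\widetilde\OO(L_j)\backslash\mathbb D_j .
\]
This is the quotient of a Shimura variety for $\SO(2+8lj,2)$ by the reflection in a root of $E_8$. So it has a canonical model over $\Q$.

By \cite[1.13.2, 1.14.2]{Nik}, $X_j(\C)$ classifies even lattices $L'$ of signature $(2+8lj,2)$ together with an isomorphism of their discriminant form with that of $L$ and a line $\C\ell$ as above. A point of $X_0$ also gives such data. Adding $\Lambda_b$ to $L'$ defines maps
\[
\iota_b\colon X_j\to X_{j+1}\qquad(j\geq0,\ 0\leq b\leq h).
\]
They come from morphisms of Shimura data, so they are defined over $\Q$. They commute with each other.

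Put $S=\Q[\iota_0,\dots,\iota_h]$. A \emph{module} means a graded $S$-module on which each $\iota_b$ lowers the degree by one. Pull-back makes
\[
\mathcal H^q=\bigoplus_{j\geq1}\widetilde H^q(X_j,\Q)
\]
a module, where $\widetilde H$ denotes reduced cohomology. Let $\fI_a\subset S$ be the homogeneous ideal of relations among $\theta_0^{(a)},\dots,\theta_h^{(a)}$. Its zero set in $\mathbf P^h$ has dimension at most $a(a+1)/2$.

\subsection{Cohomology in low degrees}
For $k\leq n$, $\mu\in(L^\vee/L)^k$ and a semi-positive matrix $B$, let $[Z_j(B,\mu)]\in H^{2k}(X_j,\Q)$ be the class of Kudla's special cycle, which is defined over $\Q$ \cite{Ku97}. By Kudla and Millson \cite{KM}, the series
\[
\mathsf Z_j(\mu)=\sum_B[Z_j(B,\mu)]\,q^B
\]
is a Siegel modular form of genus $k$ and weight $2+4lj$, and it is the class of their theta form. It satisfies $\iota_b^*\mathsf Z_{j+1}(\mu)=\theta_b^{(k)}\mathsf Z_j(\mu)$; see \cite[\S7]{Ku19} or Proposition~\ref{forms} below.

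\begin{proposition}\label{stable}
\begin{enumerate}
\item We have $\mathcal H^q=0$ if $q=0$ or if $q<2n$ is odd. For $a\leq n$ and $j\geq1$, the motive $H^{2a}(X_j)$ is a direct sum of copies of $\Q(-a)$.
\item For $1\leq a\leq n$, the ideal $\fI_a$ annihilates $\mathcal H^{2a}$.
\item For $j\geq1$ and $q\leq j+3$, the natural map $F^nH^q(X_j,\C)\to H^q(F^nA^\bullet(X_j))$ is bijective.
\end{enumerate}
\end{proposition}

The map in (3) forgets the logarithmic structure at infinity. It comes from a functorial morphism of complexes, also in the presence of quotient singularities \cite{DB}.

\begin{proof}
We use the following result \cite[\S1]{BLMM}, \cite{VZ}. On a connected Shimura variety for $\SO(p,2)$, the cohomology of degree $q<p/2$ vanishes for odd $q$. For $q=2a$ it is spanned by the classes $c_1(\cL)^{a-k}[Z]$, where $k\leq a$ and $Z$ is the connected cycle orthogonal to a positive definite rational subspace of dimension $k$. This applies to $X_j$ for $q\leq2n$, since $l\geq n$.

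We claim that $[Z]$ is a combination of the classes $[Z_j(B,\mu)]$. Let $x$ be a basis of the intersection of the subspace with $L_j^\vee$. Let $x'$ be another basis of a primitive sublattice of $L_j^\vee$, with $Q(x')=Q(x)$ and $x'\equiv x$ modulo $L_j$. Embed $L_j$ primitively in an even unimodular lattice $\mathbb L$, with positive definite complement $P$. Then $\mathbb L/P=L_j^\vee$, and the preimages of $\Z x$ and $\Z x'$ are isometric primitive sublattices of $\mathbb L$. Their complements are indefinite of rank $4+8lj-k$, with discriminant groups on at most $4+k$ generators. By \cite[1.14.4]{Nik}, an element of $\widetilde\OO(L_j)$ carries $x$ to $x'$. By \cite[1.13.5]{Nik}, $x^\perp$ contains a vector of norm $-2$, whose reflection interchanges the two components of $\mathbb D_j$. So the primitive tuples contribute a positive multiple of $Z$ to $Z_j(Q(x),x\bmod L_j)$. The other tuples give cycles with smaller $\det B$, and the claim follows by induction.

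This proves (1). If $F\in\fI_a$ is homogeneous, then $F(\theta^{(k)})=0$ for all $k\leq a$. Hence $F$ kills $\mathsf Z_j(\mu)$, which proves (2).

For (3) we may pass to a smooth Galois cover. The boundary of its Baily--Borel compactification has codimension at least $8lj+1$. By \cite[Theorem 1]{Ohs}, in degrees $q<8lj$ the analytic Hodge spectral sequence degenerates and Hodge symmetry holds. So $H^q(F^kA^\bullet)$ is a subspace $F^k_{\mathrm{an}}$ of $H^q$ containing $F^k$, and
\[
\dim F_{\mathrm{an}}^k+\dim F_{\mathrm{an}}^{q-k+1}=\dim H^q .
\]
As the weights of $H^q$ are at least $q$, we also have $\dim F^k+\dim F^{q-k+1}\geq\dim H^q$. Therefore $F_{\mathrm{an}}^k=F^k$.
\end{proof}

\subsection{The Siegel variety}
Let $\Gamma\subset\Sp_{2n}(\Z)$ be the principal congruence subgroup of a sufficiently divisible level, and put $\cA=\Gamma\backslash\fH_n$. We use the model over $\Q$ on which a modular form is rational exactly when its Fourier coefficients are. Let $\oA$ be a smooth projective toroidal compactification, with boundary $D$ and Hodge line bundle $\omega$. Then $\Omega^d=\omega^{n+1}(-D)$; see \cite{FC}.

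By Harris \cite[\S\S2--3]{Har}, the cohomology of $\omega^k$ is computed by the Dolbeault forms on $\cA$ of moderate growth, and that of $\omega^k(-D)$ by the rapidly decreasing ones. Here the growth conditions are imposed on all derivatives. Serre duality is given by $(2\pi i)^{-d}\int_\cA$.

\section{A generalization of the Kudla--Millson form}

In this section, we construct two closed theta forms on $X_j\times\cA$, lying in $F^n$ and in $\overline F{}^n$, and a homotopy between them.

\subsection{The definition}
Let $\mathcal T$ be a manifold of parameters. We consider forms on $\mathcal T\times\fH_n\times\mathbb D_j$ modulo the ideal generated by the entries of $d\tau$. The differential is $\dd=d_{\mathcal T}+\bar\partial_\tau+d_{\mathbb D}$. Let $\delta$ be the Chern connection of $\cL^\vee$, and let $\Omega$ be its curvature. Take a local section $\ell$ of $\cL$ with $(\ell,\bar\ell)=-1$. For $x\in(L_j\otimes\R)^n$, put
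\[
s=2\sqrt\pi\,(x,\ell),\qquad s^*=\tp\bar s\,y,\qquad
G(x)=e^{2\pi i\operatorname{tr}(Q(x)\tau)}e^{-s^*s},\qquad \kappa=y^{-1}\bar\partial y .
\]
We view $s$ as a section of $\cL^\vee\otimes\C^n$ and $s^*$ as a section of its dual. Write $x=x_++x_-$, with $x_-$ in the negative plane defined by $\ell$. Then $s$ depends only on $x_-$, while $\delta s$ is a $(1,0)$-form depending only on $x_+$.

For a matrix $R$ of two-forms, and a column $\alpha$ and a row $\alpha^*$ of one-forms, put
\[
\fD(R;\alpha,\alpha^*)=\det(R)\exp(-\alpha^*R^{-1}\alpha).
\]
This is a polynomial in the entries, namely the Berezin integral of $\exp(\bar\zeta R\zeta+\bar\zeta\alpha+\alpha^*\zeta)$ over odd variables $\zeta,\bar\zeta$. Each monomial has exactly one factor from each row of $(R\ \alpha)$ and from each column of $\binom R{\alpha^*}$.

\begin{definition}
Let $T\colon\mathcal T\times\fH_n\to M_n(\C)$ be smooth, with $T(\gamma\tau)=\bar JT(\tau)\bar J^{-1}$ for $\gamma\in\Gamma$. Let $R$ be the curvature of the connection $\nabla=\delta+\kappa T$ on $\cL^\vee\otimes\C^n$. We define
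\[
U_T(x)=\Bigl(\frac i{2\pi}\Bigr)^nG(x)\,\fD(R;\nabla s,\nabla s^*),\qquad
\Theta_j(T)=\sum_{x\in(L_j^\vee)^n}\psi(x)\,U_T(x).
\]
On $X_0$, we sum over the dual of the lattice attached to the point.
\end{definition}

For a polynomial $P$ in $x$, let ${:}P{:}$ be its Wick ordering with respect to the Gaussian $|G|^2$. Thus $P\mapsto{:}P{:}\,G$ is the passage from the Fock model of the Weil representation to the Schr\"odinger model \cite{KM}. The transformation law of theta series is as follows. The value of $\sum\psi(x){:}P{:}G$ at $\gamma\tau$ is $\det J^{1+4lj}\det\bar J$ times the value at $\tau$ of the series for $P(Jx_+,\bar Jx_-)$.

\begin{proposition}\label{forms}
\begin{enumerate}
\item The form $U_T$ is closed. Moreover $U_0\in F^n$ and $U_1\in\overline F{}^n$ along $\mathbb D_j$.
\item Put $DT=y^{-1}\dd(yTy^{-1})y$. Then
\begin{equation}\label{wick}
U_T=\Bigl(\frac i{2\pi}\Bigr)^nG\cdot{:}\fD\bigl(-\kappa\wedge DT;\ \delta s+\kappa Ts,\ \tp(\delta\bar s)y+s^*\kappa(1-T)\bigr){:}\,.
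\end{equation}
In particular, the components of $U_0$ and $U_1$ without $d\bar\tau$ are both the Kudla--Millson form.
\item $\Theta_j(T)$ is a form on $\mathcal T\times\cA\times X_j$ with values in $\omega^{2+4lj}$, and $\iota_b^*\Theta_{j+1}(T)=\theta_b\Theta_j(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $s^*s+\nabla s^*R^{-1}\nabla s=\dd(s^*R^{-1}\nabla s)$, so $U_T$ is closed; this is the argument of \cite{MQ}. A direct computation, using $\dd\kappa=-\kappa^2$, gives
\[
\nabla s=\delta s+\kappa Ts,\quad \nabla s^*=\tp(\delta\bar s)y+s^*\kappa(1-T),\quad R=\Omega+\dd(\kappa T)+(\kappa T)^2 .
\]
For $T=0$ and $T=1$ we get $R=\Omega$. In the first case every row of $(R\ \nabla s)$ lies in $F^1$. In the second case every column of $\binom R{\nabla s^*}$ lies in $\overline F{}^1$.

(2) Write $\la\ \ra$ for the Gaussian expectation. By the Berezin formula, $\fD(R;\nabla s,\nabla s^*)$ is the Wick ordering of the same expression with $R$ replaced by $R+\la\nabla s\wedge\nabla s^*\ra$. We have $\la ss^*\ra=1$. If $\beta$ is the component of $d\ell$ in the positive space, then $\Omega=-(\beta\wedge\bar\beta)$ and $\la\delta s\wedge\tp\delta\bar s\ra=(\beta\wedge\bar\beta)y^{-1}$. Hence the new matrix is
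\[
\dd(\kappa T)+(\kappa T)^2+\kappa T\kappa(1-T)=-\kappa\wedge DT .
\]

(3) Under $\gamma$ we have
\[
y\mapsto\tp J^{-1}y\bar J^{-1}=\tp\bar J^{-1}yJ^{-1},\qquad\kappa\mapsto J\kappa\bar J^{-1},\qquad DT\mapsto\bar J\,DT\,\bar J^{-1}.
\]
Substitute also $(Jx_+,\bar Jx_-)$ for $x$. Then the three arguments $(R';\alpha,\alpha^*)$ of $\fD$ in (\ref{wick}) become $(JR'\bar J^{-1};J\alpha,\alpha^*\bar J^{-1})$. So $\fD$ is multiplied by $\det J/\det\bar J$, and the total factor is $\det J^{2+4lj}$. The last formula holds because, along the smaller domain, $s$ does not depend on the component of $x$ in $\Lambda_b$.
\end{proof}

Fix a smooth function $\chi\colon\R\to[0,1]$ which is $0$ for $t\leq1/3$ and $1$ for $t\geq2/3$. Take $\mathcal T=\R$, and integrate along it to get
\begin{equation}\label{homotopy}
\cN_j=\int_\R\Theta_j(\chi(t)),\qquad \dd\cN_j=\Theta_j(1)-\Theta_j(0).
\end{equation}
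These forms have moderate growth. Since $n>2$, the forms $\Theta_0(0)$ and $\Theta_0(1)$ vanish. So $\cN_0$ is closed. It descends to $Y$.

\subsection{Two theta lifts}
Fix a real place $v$ of $E$. Put $\omega_f=2\pi if^v(\tau_1)d\tau_1$ and $\omega_g=2\pi ig^v(\tau_2)d\tau_2$, and
\[
\eta_1=\overline{\omega}_f\wedge\omega_g,\qquad\eta_2=\omega_f\wedge\omega_g .
\]
Both forms lie in $F^1$, and $\Omega\wedge\eta_k=0$. We define
\[
\theta(\psi,\eta_k)=\int_Y\cN_0\wedge\eta_k .
\]
It is a $\bar\partial$-closed $(0,m)$-form on $\cA$ with values in $\omega^2$.

Let $\phi_k$ be the cusp form on $H$ attached to $\eta_k$. For a polynomial $P$, let $\theta(P\otimes\psi,\phi_k)$ be its theta lift to $\Sp_{2n}$. The coefficients of $\theta(\psi,\eta_k)$ are such lifts. We need two facts about them.

First, the constant term along the parabolic subgroup with Levi factor $\GL_r\times\Sp_{2n-2r}$ is obtained by keeping only the tuples $x$ whose last $r$ entries vanish \cite[I.1]{Ral}. Second, all lifts of $\phi_k$ to $\SL_2$ vanish. Indeed, their nonconstant Fourier coefficients are periods over conjugates of the diagonal $\mathrm{PGL}_2$, and $f\neq g$.

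Hence the constant term vanishes for $r\geq n-1$. For $r\leq n-2$ it has exponent $|\det|^2$, and $2<n-(r-1)/2$. So the lifts are square integrable, by Langlands's criterion. They need not be cuspidal, and the next proposition takes the place of cuspidality.

\begin{proposition}\label{decay}
There is a smooth form $\beta_k$, square integrable with all its derivatives and of moderate growth, such that $\theta(\psi,\eta_k)+\bar\partial\beta_k$ is rapidly decreasing.
\end{proposition}

\begin{proof}
We replace $\chi(t)$ by a family adapted to the cusps. For $\tau\in\fH_n$, give $(a,a')\in\Z^{2n}$ the length of the row $a\bar\tau+a'$ for the hermitian form $y^{-1}$. Let $\mathsf m_1\leq\dots\leq\mathsf m_{2n}$ be the successive minima, and let $1\leq r\leq n$. Where $\mathsf m_{r+1}/\mathsf m_r$ is large, the vectors of length at most $\mathsf m_r$ span a subspace $W_r$ of dimension $r$. It is isotropic, since $\mathsf m_n\mathsf m_{n+1}$ is bounded. The subspaces $W_r$ defined at a given point form a flag.

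Let $C_r\subset\C^n$ be the common kernel of the rows attached to $W_r$. Let $p_r$ be the orthogonal projector onto $C_r^\perp$, for the form $y$. The function $\log(\mathsf m_{r+1}/\mathsf m_r)$ is Lipschitz and $\Sp_{2n}(\Z)$-invariant. By smoothing it we obtain an invariant function $\rho_r\colon\fH_n\to[0,1]$ with bounded derivatives, which is supported where $W_r$ is defined and equals $1$ when the ratio is very large. Put
\[
\Sigma=\sum_r\rho_rp_r,\qquad T_u=\chi(t+u\Sigma)\quad(t\in\R,\ 0\leq u\leq1).
\]
Then $T_u$ has the required equivariance. It is $0$ for $t\leq-n$ and $1$ for $t\geq1$.

Put $\theta'=\int_Y\int_\R\Theta_0(T_1)\wedge\eta_k$. Integration over $u$ gives $\theta'=\theta(\psi,\eta_k)+\bar\partial\beta_k$. By (\ref{wick}), the coefficients of $\beta_k$ and $\theta'$ on $\Sp_{2n}(\R)$ are finite sums $\sum c_\nu\theta_\nu$. Here the $\theta_\nu$ are theta lifts of $\phi_k$, and the $c_\nu$ are bounded with all their derivatives. This proves the assertion on $\beta_k$.

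It remains to estimate $\theta'$. After a translation by $\Sp_{2n}(\Z)$, which changes only $\psi$, we may work on the standard Siegel set. Suppose that the largest simple root is the one attached to the $r$-th maximal parabolic subgroup, and that it is large. Then $\rho_r=1$ and $C_r=\C^{n-r}\times0$. Each $\theta_\nu$ differs from its constant term $\theta_\nu^0$ along this subgroup by a rapidly decreasing function \cite[I.2]{MW}. So it suffices to show that $\sum c_\nu\theta_\nu^0=0$ here. In other words, we must show that the tuples $x=(x',0)$, with $x'\in V^{n-r}$, contribute zero to $\theta'$. For these tuples, $s$ takes values in $C_r$.

The eigenvalues of $\Sigma$ on $C_r^\perp$ exceed those on $C_r$ by at least one. Hence, near any $(t,\tau)$, one of the following holds.

(a) $T_1=0$ on $C_r$. Then $\nabla$ preserves $C_r$ and equals $\delta$ on it. So $U_{T_1}(x)=U_0(x')\det(iR''/2\pi)$, where $U_0(x')$ is the form of genus $n-r$ and $R''$ is the curvature on $\C^n/C_r$. The matrix $R''-\Omega$ does not involve $Y$, and $\Omega\wedge\eta_k=0$. So we need only see that $\int_Y\sum\psi(x',0)U_0(x')\wedge\eta_k=0$. If $n-r\geq2$, the integrand lies in $F^3=0$. If $n-r=1$, the integral is a lift to $\SL_2$. If $n=r$, it vanishes for degree reasons.

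(b) $T_1=1$ on $C_r^\perp$. The last column $c$ of $y^{-1}$ lies in $C_r^\perp$ and satisfies $\dd c+\kappa c=0$. Hence $Rc=\Omega c$. Since $s^*c=0$, we also have $(\nabla s^*)c=0$. So $U_{T_1}(x)$ is divisible by $\Omega$, and $U_{T_1}(x)\wedge\eta_k=0$.
\end{proof}

\section{The regulator formula}

In this section, we construct the extensions. The main point is that the class of $\Theta_j(0)$, with all its components, is motivic.

\subsection{Rigidity}
Consider the complex of modules
\[
\cM=\bigoplus_{j\in\Z}\cM_j,\qquad \cM_j=R\Gamma(\oA,\Omega^d\otimes\omega^{-2-4lj})[d],
\]
on which $\iota_b$ acts by multiplication by $\theta_b$. It lies in degrees $\leq0$, and $H^0(\cM_j)$ is dual to the space of modular forms of weight $2+4lj$. Morphisms between complexes of modules are taken in the derived category.

\begin{lemma}\label{vanish}
Let $1\leq a<n$, and let $C$ be a module annihilated by $\fI_a$. Then $\Hom(\cM,C[k])=0$ for $k\leq2(n-a)$.
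\end{lemma}

\begin{proof}
The $\theta_b$ define a morphism $\oA\to\mathbf P^h$, which is finite on the Satake compactification. By Grauert--Riemenschneider vanishing, the derived direct image of $\Omega^d\otimes\omega^{-2}$ is a single sheaf $\mathcal G$. The projection formula gives
\[
\cM\otimes^{\mathrm L}_SS/\fI_a=\bigoplus_jR\Gamma\bigl(\mathbf P^h,\mathcal G\otimes^{\mathrm L}\mathcal O_{V(\fI_a)}(-j)\bigr)[d].
\]
This complex lies in degrees at most $a(a+1)/2-d=-(n-a)(n+a+1)/2$. As $n+a\geq4$, this number is less than $-2(n-a)$. The lemma follows by adjunction.
\end{proof}

Put $A=\bigoplus_{j\geq0}A^\bullet(X_j)/\C$, and let $A_+$ be its quotient by the term $j=0$. We represent $\cM\otimes\C$ by smooth Dolbeault forms on $\oA$; these are rapidly decreasing on $\cA$. For such a form $\alpha$ in $\cM_j$, put
\[
\Theta^0(\alpha)=\frac1{(2\pi i)^d}\int_\cA\Theta_j(0)\wedge\alpha ,
\]
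with the value zero if $j<0$. Define $\Theta^1$ and $\cN$ in the same way from $\Theta_j(1)$ and $\cN_j$. We use the Koszul sign rule. By Proposition~\ref{forms} and (\ref{homotopy}), $\Theta^0$ and $\Theta^1$ are $S$-linear chain maps $\cM\otimes\C\to A[2n]$, and $\cN$ is an $S$-linear homotopy between them.

Call a bounded complex $P$ of finitely generated free modules a \emph{finite complex}. Replace each generator of degree $j\geq1$ by the complex $X_j\to\operatorname{Spec}\Q$, and the other generators by zero. This gives a complex of varieties, and hence motives $\mathsf H^q(P)$, contravariant in $P$. Their complex Betti realizations are $\Hom(P,A_+[q])$.

\begin{proposition}\label{rigid}
Let $P$ be a finite complex and $u\colon P\to\cM$ a morphism. Then the class $\Theta^0\circ u=\Theta^1\circ u\in\mathsf H^{2n}(P)_\C$ is the image of the Betti generator under a morphism of motives $\Q(-n)\to\mathsf H^{2n}(P)$.
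\end{proposition}

\begin{proof}
Choose a resolution of $\cM$ by free modules in cohomological degrees $\leq0$. It is the filtered union of finite subcomplexes $P_\alpha$, and $u$ factors through one of them. Restriction to the term of degree zero gives a morphism of motives
\[
\mathsf H^{2n}(P_\alpha)\to\mathsf H^{2n}(P_\alpha^0).
\]
Its target is a sum of copies of $\Q(-n)$, by Proposition~\ref{stable}. Let $B_\alpha$ be its kernel.

By the hypercohomology spectral sequence, $B_\alpha$ has a functorial filtration by subquotients of the spaces
\[
\Hom(P_\alpha,\mathcal H^{2a}[2n-2a]),\qquad 1\leq a<n .
\]
These spaces are finite-dimensional, so their inverse limit over $\alpha$ is $\Hom(\cM,\mathcal H^{2a}[2n-2a])$. It vanishes by Proposition~\ref{stable} and Lemma~\ref{vanish}. Therefore, for each $\alpha$ there is $\beta\geq\alpha$ such that $B_\beta\to B_\alpha$ is zero.

It follows that $\mathsf H^{2n}(P_\beta)\to\mathsf H^{2n}(P)$ factors through $\mathsf H^{2n}(P_\beta)/B_\beta$, which is a sum of copies of $\Q(-n)$. We need only check that the image of $\Theta^0$ in $\mathsf H^{2n}(P_\beta^0)$ is rational. By Proposition~\ref{forms} (2), its components are the values of rational linear forms on the modular forms $\sum_\mu\psi(\mu)\mathsf Z_j(\mu)$. These have rational Fourier coefficients, so the image is rational.
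\end{proof}

\subsection{The extensions}
Put $\mathbf H=H^m(\oA,\omega^2)$. This is a finite-dimensional $\Q$-vector space, dual to $H^{-m}(\cM_0)$. We write $r_v$ for the $v$-component of the regulator, and we regard its values as cohomology classes on $X_0(N_f)\times X_0(N_g)$.

\begin{theorem}\label{regulator}
There is an element $\xi(\psi)\in\mathbf H\otimes\Ext^1(\Q(0),M(n))$ such that, for every real place $v$ of $E$ and $k=1,2$,
\[
\int r_v(\xi(\psi))\wedge\eta_k=(2\pi i)^n\,[\theta(\psi,\eta_k)]\qquad\text{in }\mathbf H\otimes\C .
\]
\end{theorem}

\begin{proof}
For a complex of modules $C$, let $\Kos(C)$ be the total complex of the Koszul complex
\[
\cdots\to\textstyle\bigwedge^2\Q^{h+1}\otimes C_2\to\Q^{h+1}\otimes C_1\to C_0 ,
\]
with $C_p$ placed in degree $-p$. Its quotient $\Kos_+(C)=\Kos(C)/C_0$ is $\Hom_S(P,C)$ for a finite complex $P$. The complexes $\Kos(A)$ and $\Kos_+(A)$ compute the cohomology of complexes of varieties $\mathbb X$ and $\mathbb X_+$. As $X_0$ is an affine surface, we have an exact sequence of motives
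\begin{equation}\label{les}
H^1(\mathbb X_+)\to H^2(X_0)\to H^2(\mathbb X)\to H^2(\mathbb X_+)\to0 .
\end{equation}
The first term is built from subquotients of the $H^{p+1}(X_p)$ with $p\geq1$. For $p=1$ these are sums of copies of $\Q(-1)$, and for $p\geq2$ their weights are at least three. The motive $M$ is pure of weight two, and it contains no $\Q(-1)$ because $f\neq g$. So the first term maps to zero under the composition $H^2(X_0)\to H^2(Y)\to M$ of the normalized trace and the projection.

Let $\lambda\in H^{-m}(\cM_0)$. Since the $\theta_b$ have no common zero, $\Kos(\cM)$ is acyclic. Hence $\lambda$ is the boundary of a unique class in $H^{-m-1}\Kos_+(\cM)$. We have $2n-m-1=2$, so Proposition~\ref{rigid} turns this class into a morphism $\Q(-n)\to H^2(\mathbb X_+)$. Pull back (\ref{les}) along this morphism, push it out to $M$, and twist by $\Q(n)$. We obtain an extension $\xi_\lambda$ of $\Q(0)$ by $M(n)$.

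To compute its regulator, represent $\lambda$ by a Dolbeault form. Choose $u\in\Kos(\cM\otimes\C)$ with boundary $\lambda$. Since $\Theta^0(\lambda)=\Theta^1(\lambda)=0$, the elements
\[
e^0=\Theta^0(u)\in\Kos(F^nA),\qquad e^1=\Theta^1(u)\in\Kos(\overline F{}^nA)
\]
are cocycles of degree two. Both lift the image of the generator of $\Q(-n)$. By Proposition~\ref{stable} (3), the class of $e^0$ lies in the Hodge filtration $F^nH^2(\mathbb X)$. Likewise, that of $e^1$ lies in $\overline F{}^n$. Therefore $e_F=(2\pi i)^ne^0$ and $\varphi_\infty e_F=(2\pi i)^ne^1$.

The homotopy $\cN$ shows that $e^1-e^0$ is cohomologous to $\pm\cN(\lambda)\in A^2(X_0)$, with a sign depending only on $n$. Hence
\[
\int r_v(\xi_\lambda)\wedge\eta_k=\pm(2\pi i)^n\int_Y\cN(\lambda)\wedge\eta_k=\pm(2\pi i)^n\la[\theta(\psi,\eta_k)],\lambda\ra .
\]
Here we used that $\eta_k$ is a rapidly decreasing Hecke eigenform and that $\cN(\lambda)$ has moderate growth. Now let $\lambda$ run over a basis, with dual basis $\lambda^\vee$, and put $\xi(\psi)=\pm\sum\lambda^\vee\otimes\xi_\lambda$.
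\end{proof}

\section{The inner product formula}

Let $\mathbf H_!\subset\mathbf H$ be the image of $H^m(\oA,\omega^2(-D))$. By Proposition~\ref{decay}, the classes $[\theta(\psi,\eta_k)]$ lie in $\mathbf H_!\otimes\C$. In this section, we define an alternating form on $\mathbf H_!$ and evaluate it on these classes.

\subsection{An alternating form}\label{alt}
Let $\fp^\pm\subset\mathfrak{sp}_{2n}(\C)$ be the usual abelian subalgebras. Their weights under $\GL_n$ are $\pm(e_a+e_b)$, and we regard $\fp^+$ as a symmetric matrix of variables.

We construct a Rankin--Cohen operator by Ibukiyama's method \cite{Ibu}. Let $X=(X_1\ X_2)$ be a $4\times8$ matrix of variables, and put $B_k=X_k\tp X_k$. There is a unique pluriharmonic polynomial congruent to $\det(X_1)^{n-3}$ modulo the entries of $B_1+B_2$. Since $n$ is odd, it is invariant under $\OO(4)\times\OO(4)$. So it is a rational polynomial $P(B_1,B_2)$. By uniqueness, $P$ is symmetric, transforms under $\GL_4$ by $\det^{n-3}$, and satisfies
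\begin{equation}\label{symbol}
P(B,-B)=\det(B)^{(n-3)/2}.
\end{equation}
For $n=3$ we have $P=1$.

Suppose $n\geq5$, and evaluate $P$ on the upper left $4\times4$ blocks of two copies of $\fp^+$. We get a vector in the tensor square of the generalized Verma module of scalar weight two. It is killed by $\fp^-_{ab}$ for $a,b\leq4$ by pluriharmonicity, and by the other $\fp^-_{ab}$ for weight reasons. It is a highest weight vector for $\GL_n$, of weight $(n+1,n+1,n+1,n+1,4,\dots,4)$. This is also the weight of the exterior product of the $2m$ variables $\fp^+_{ab}$ with $a\leq4$ and $a\leq b$.

We therefore obtain, for all odd $n\geq3$, a symmetric covariant bidifferential operator
\[
[\ ,\ ]\colon\omega^2\times\omega^2\to\Omega^{2m}(\log D).
\]
It is defined over $\Q$ and has logarithmic poles along $D$ \cite[Chapter VI]{FC}. In coordinates, it is a rational polynomial of degree $2n-6$ in the $(2\pi i)^{-1}\partial/\partial\tau_{ab}$, with values in $2m$-fold products of the $2\pi i\,d\tau_{ab}$. It maps $\omega^2(-D)\times\omega^2$ to $\Omega^{2m}$.

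Put $c=\partial\bar\partial\log\det y$. Up to sign, it represents the algebraic Chern class of $\omega$. For $\alpha\in H^m(\omega^2(-D))$ and $\alpha'\in\mathbf H$, define
\begin{equation}\label{pairing}
\{\alpha,\alpha'\}=\frac1{(2\pi i)^d}\int_\cA[\alpha,\alpha']\wedge c^{\,d-2m}\ \in\Q .
\end{equation}
Since $m$ is odd, this pairing is alternating on $H^m(\omega^2(-D))$. It therefore descends to $\mathbf H_!$. By Proposition~\ref{decay} and Stokes's theorem for integrable forms on a complete manifold, the integral (\ref{pairing}) may be computed directly with the square integrable forms $\theta(\psi,\eta_k)$.

\subsection{Explicit computations in the Fock model}
We work at $\tau=i1_n$ and $(\tau_1,\tau_2)=(i,i)$. For $x=\left(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\right)$, we can choose $\ell$ so that
\begin{gather*}
s=\sqrt\pi\,(x_1-x_4-i(x_2+x_3)),\qquad\delta s=\tfrac i2(w\,d\tau_1-\bar w\,d\tau_2),\\
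w:=\sqrt\pi\,(x_1+x_4+i(x_3-x_2)).
\end{gather*}
The Fock space is the polynomial ring in the independent variables $w_a,\bar w_a,s_a,\bar s_a$, for $1\leq a\leq n$. The variables $w_a,\bar w_a$ have weight $e_a$, and $s_a,\bar s_a$ have weight $-e_a$. Up to constants in $\Q(i)^\times$ on the two terms, $\fp^+_{ab}$ acts by
\begin{equation}\label{pplus}
(w_a\bar w_b+w_b\bar w_a)+(\partial_{s_a}\partial_{\bar s_b}+\partial_{s_b}\partial_{\bar s_a}).
\end{equation}
Put
\[
\Delta_+=w_1\bar w_2-w_2\bar w_1,\qquad\Delta_-=s_{n-1}\bar s_n-s_n\bar s_{n-1},\qquad\Phi=w_1^2\Delta_+^{n-3}\Delta_- .
\]

Let $\sigma(x)=x\operatorname{diag}(1,-1)$. This involution changes the sign of $Q$ and normalizes $K$. Put $\psi^\sigma=\psi\circ\sigma$ and $P^\sigma=\overline{P\circ\sigma}$. The map $P\mapsto P^\sigma$ interchanges $w$ with $s$, and $\bar w$ with $\bar s$. On $Y$, the involution is $(\tau_1,\tau_2)\mapsto(\tau_1,-\bar\tau_2)$. As $g^v$ has real coefficients, it takes $\overline\eta_1$ to $\eta_2$. Hence, up to a fixed power of $i$,
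\begin{equation}\label{conj}
\overline{\theta(P\otimes\psi,\phi_1)}=\theta(P^\sigma\otimes\psi^\sigma,\phi_2).
\end{equation}

Let $\nu_1$ and $\nu_2$ be the coefficients of $d\tau_1\wedge d\bar\tau_2$ and $d\bar\tau_1\wedge d\bar\tau_2$ in $\int_\R\fD$, where $\fD$ is the polynomial in (\ref{wick}) for $T=\chi(t)$. Then $\theta(\psi,\eta_k)$ is the lift of $\phi_k$ by $\pi^{-n}\nu_k\otimes\psi$, up to $\Q(i)^\times$. We view $\nu_k$ as a $\GL_n$-equivariant map from $\det^2\otimes\bigwedge^m\fp^-$ to the Fock space. It is defined over $\Q(i)$. Let $\Pi_1$ and $\Pi_2$ be the representations of highest weights
\[
2e_1-(n-2)(e_{n-1}+e_n),\qquad e_1+e_2-(n-3)e_{n-1}-(n-1)e_n .
\]

\begin{lemma}\label{ktypes}
The map $\nu_k$ is nonzero and factors through $\Pi_k$. Up to $\Q(i)^\times$, the highest weight vector in the image of $\nu_1$ is $w_1^2\Delta_-^{n-2}$, and the lowest weight vector in the image of $\nu_2$ is $\Phi^\sigma$.
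\end{lemma}

\begin{proof}
The representation $\bigwedge^m\fp^+$ is multiplicity free. Its constituents have Frobenius symbols $(a_1,\dots,a_k\mid a_1-1,\dots,a_k-1)$, where $n\geq a_1>\dots>a_k\geq1$ and $\sum a_j=m$ \cite[I.5]{Mac}. If $k\geq3$, the corresponding highest weight in $\det^2\otimes\bigwedge^m\fp^-$ has three negative entries, so it does not occur in the Fock space. The remaining cases are $(n-1,n-2)$ and $(n,n-3)$, with a zero part omitted. They give $\Pi_1$ and $\Pi_2$.

By (\ref{wick}), $\nu_1$ has degrees $(2,0,n-2,n-2)$ in $(w,\bar w,s,\bar s)$. The map $\nu_2$ has degrees $(1,1,n-1,n-3)$ and is alternating in $w,\bar w$. This excludes $\Pi_2$ for $\nu_1$ and $\Pi_1$ for $\nu_2$. It also determines the extreme weight vectors as stated.

It remains to prove that $\nu_k\neq0$. The matrix $\kappa=\frac i2d\bar\tau$ is symmetric. Evaluate the polynomials at $w=e_1$, $\bar w=e_2$, $s=e_n$, $\bar s=e_{n-1}$. Up to nonzero factors, $\nu_1$ and $\nu_2$ become
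\[
\sum_{a,b\geq2}\pm\kappa_{ab}\prod_{a'\neq1,a}\kappa_{a'n}\prod_{b'\neq1,b}\kappa_{n-1,b'},\qquad
\sum_{a\geq1,\,b\geq3}\pm\kappa_{ab}\prod_{a'\neq a}\kappa_{a'n}\prod_{b'\neq1,2,b}\kappa_{n-1,b'} .
\]
A term contains $\kappa_{n-1,n}$ twice unless $a=n-1$ or $b=n$. So each sum has exactly $2n-3$ nonzero terms, and these are all equal up to sign. As $2n-3$ is odd, neither sum is zero.
\end{proof}

\begin{proposition}\label{inner}
There is a constant $C\in\Q(i)^\times$, independent of $\psi$ and $v$, such that
\[
\{\theta(\psi,\eta_1),\theta(\psi^\sigma,\eta_2)\}=C\,\|\theta(\Phi\otimes\psi,\phi_1)\|^2 .
\]
The norm is taken for the invariant probability measure on $\Gamma\backslash\Sp_{2n}(\R)$.
\end{proposition}

\begin{proof}
We lift (\ref{pairing}) to the group and move all derivatives to the first factor by integration by parts. By (\ref{symbol}), the resulting operators span the irreducible representation $F\subset\Sym\fp^+$ generated by the $(n-3)/2$-th power of a principal $4\times4$ minor. For $n=3$, $F$ is trivial. So (\ref{pairing}) is a scalar times the value of the invariant trilinear form
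\[
(Z,v_1,v_2)\longmapsto\int\theta(Z\nu_1(v_1)\otimes\psi,\phi_1)\,\theta(\nu_2(v_2)\otimes\psi^\sigma,\phi_2)
\]
on an invariant tensor $\mathbf t\in F\otimes\Pi_1\otimes\Pi_2$ defined over $\Q(i)$.

The scalar lies in $\Q(i)^\times$. Indeed, the volume of $\cA$ lies in $\pi^d\Q^\times$ and cancels $(2\pi i)^{-d}$. The operator $[\ ,\ ]$ contributes $\pi^{2m-(2n-6)}=\pi^{2n}$, and the two theta forms contribute $\pi^{-2n}$.

Next we show that $\mathbf t\neq0$. Multiplication by $c^{\,d-2m}$ gives a perfect pairing between forms of types $(2m,0)$ and $(0,2m)$. So it suffices to see that the exterior product of the constituents $(n-1,n-2)$ and $(n,n-3)$ has a nonzero projection to the constituent of $\bigwedge^{2m}\fp^+$ used in \S\ref{alt}. The first contains the product of the $\fp^+_{ab}$ with $2\leq a\leq b$ and $b\geq n-1$. The second contains the product of all $\fp^+_{1b}$ and of the $\fp^+_{2b}$ with $2\leq b\leq n-2$. Together they give the product over all pairs meeting $\{1,2,n-1,n\}$, which is an extreme weight vector of the required constituent.

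Let $v_1$ be a highest weight vector of $\Pi_1$ and $v_2$ a lowest weight vector of $\Pi_2$. Then $v_1\otimes v_2$ generates $\Pi_1\otimes\Pi_2$, and its weight is $-(n-3)(e_1+e_2+e_{n-1}+e_n)$. The opposite weight is an extreme weight of $F$. Its weight space is spanned by
\[
Z_0=\det(\fp^+_{ab})_{a,b\in\{1,2,n-1,n\}}^{(n-3)/2},
\]
with $Z_0=1$ if $n=3$. Hence $Z_0\otimes v_1\otimes v_2$ spans the coinvariants of $F\otimes\Pi_1\otimes\Pi_2$, and we may replace $\mathbf t$ by it, up to $\Q(i)^\times$.

By (\ref{pplus}), $Z_0$ acts as a nonzero multiple of the $(n-3)$-th power of the determinant with rows $w,\bar w,\partial_s,\partial_{\bar s}$ and columns $1,2,n-1,n$. On $w_1^2\Delta_-^{n-2}$ this power acts as $\bigl(\Delta_+\Delta_-(\partial)\bigr)^{n-3}$. Cayley's identity $\Delta_-(\partial)\Delta_-^k=k(k+1)\Delta_-^{k-1}$ shows that $Z_0\nu_1(v_1)\in\Q(i)^\times\Phi$. We conclude by Lemma~\ref{ktypes} and (\ref{conj}).
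\end{proof}

\section{Rankin--Selberg $L$-values}

In this section, we choose $\psi$, compute the norm in Proposition~\ref{inner}, and prove the main theorem.

\subsection{The choice of $\psi$}
For $p\nmid N$, let $\psi_p$ be the characteristic function of $M_2(\Z_p)^n$. For $p\mid N$, take $x^0\in V^n$ spanning a nondegenerate subspace of dimension $\min(n,4)$. The group $H(\Q_p)$ acts freely and properly on such tuples. So $x^0$ has a compact open neighbourhood $\mathcal U$ such that $h\mathcal U\cap\mathcal U\neq\emptyset$ implies $h\in K_p$. Let $\psi_p$ be the characteristic function of $K_p\mathcal U$. Then
\begin{equation}\label{bad}
\la h\psi_p,\psi_p\ra=\|\psi_p\|^2\operatorname{char}_{K_p}(h)\qquad(h\in H(\Q_p)),
\end{equation}
and $\|\psi_p\|^2$ is a positive rational number. Put $\psi=\bigotimes_p\psi_p$. The function $\psi^\sigma$ has the same properties.

We give $K_p$ volume one. On $H(\R)^0$ we use the hyperbolic measure of $\fH_1^2$ and the probability measure of the maximal compact subgroup. Put
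\[
\mathcal P=\int\omega_f\wedge\overline\omega_f\cdot\int\omega_g\wedge\overline\omega_g .
\]
Then $\|\phi_1\|^2\in\Q^\times\mathcal P$, with a factor independent of $v$.

\begin{proposition}\label{norm}
There is a positive rational number $C'$, independent of $v$, such that
\[
\|\theta(\Phi\otimes\psi,\phi_1)\|^2=C'\pi^{4-4n}\|\phi_1\|^2L^{(N)}(f^v\otimes g^v,n).
\]
Here $L^{(N)}$ omits the Euler factors at the primes dividing $N$. The same holds for $\psi^\sigma$.
\end{proposition}

\subsection{Rallis's formula}
We use the following form of Rallis's inner product formula. Let $\phi$ be a cusp form on $\OO(V)(\A)$, and let $\Psi$ be a Schwartz function on $V(\A)^n$. If $n=3$, assume that the representation generated by $\phi$ has zero theta lift to $\Sp_4$. Then, up to a positive rational constant,
\begin{equation}\label{rallis}
\|\theta(\Psi,\phi)\|^2=\int_{\OO(V)(\A)}\la h\Psi,\Psi\ra\la h\phi,\phi\ra\,dh ,
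\end{equation}
provided that the integral converges absolutely. For $n\geq5$ this is the stable range \cite{Li}. For $n=3$ it is the inner product formula of Gan, Qiu and Takeda \cite{GQT} in the second term range.

Put $K^N=\prod_{p\nmid N}\OO(M_2(\Z_p))$. Extend $\phi_1$ to a $K^N$-invariant cusp form $\phi$ on $\OO(V)(\A)$ supported on $\OO(V)(\Q)H(\A)K^N$. Take $\Psi=\Phi\otimes\psi$. Then $\theta(\Psi,\phi)$ is a rational multiple of $\theta(\Phi\otimes\psi,\phi_1)$.

Let us check the hypothesis for $n=3$. Two irreducible representations of $\OO(2,2)$ contain the discrete series generated by $\phi_1$, and they differ by $\det$. Their lowest $\OO(2)\times\OO(2)$-types are those of $w_1^2$ and of $\Phi=w_1^2\Delta_-$. The first is the theta lift of the weight two discrete series of $\SL_2(\R)$. By the conservation relation \cite{SZ}, the second does not occur for $\Sp_4(\R)$. Both sides of (\ref{rallis}) involve only the component of $\phi$ of the second type, so the formula applies.

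The coefficient $\la h\phi,\phi\ra$ vanishes unless $\det h$ takes the same value at all places dividing $N\infty$. If this value is $-1$, the coefficient is an inner product on $H$ between forms in $\pi_f\otimes\pi_g$ and in $\pi_g\otimes\pi_f$. It vanishes because $g$ is not a twist of $f$. So (\ref{rallis}) reduces to an integral over $H(\A)$. The other component of $H(\R)$ does not contribute, since it takes $\phi_1$ into the conjugate discrete series.

\subsection{Local zeta integrals}
The integral is now $\|\phi_1\|^2$ times a product of local integrals $Z_p$ and $Z_\infty$. For $p\mid N$, (\ref{bad}) gives $Z_p=\|\psi_p\|^2$.

\begin{lemma}
For $p\nmid N$, we have $Z_p=(1-p^{-2n})(1-p^{2-2n})L_p(f^v\otimes g^v,n)$.
\end{lemma}

\begin{proof}
Represent $h$ by integral matrices $g_1,g_2$, not both divisible by $p$, whose determinants have valuation $e$. By the theory of elementary divisors, $M_2(\Z_p)\cap hM_2(\Z_p)$ has index $p^e$ in $M_2(\Z_p)$. So $\la h\psi_p,\psi_p\ra=p^{-en}$. The sum over all pairs of integral matrices gives the Hecke operator $T(p^e)\otimes T(p^e)$. Removing the pairs divisible by $p$, we get
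\[
Z_p=(1-p^{-2n})\sum_{e\geq0}a_{p^e}(f^v)\,a_{p^e}(g^v)\,p^{-en}.
\]
The sum equals $(1-p^{2-2n})L_p(f^v\otimes g^v,n)$.
\end{proof}

\begin{lemma}
We have
\[
Z_\infty=\frac{16\pi^2\,\|\Phi\|^2}{(2n-1)(2n-2)},
\]
and $\|\Phi\|^2$ is a positive rational number.
\end{lemma}

\begin{proof}
The Gaussian $G$ has rational square norm, and so do the Wick monomials in $w,\bar w,s,\bar s$. This gives the second assertion.

The integrand is bi-invariant under the maximal compact subgroup. So take $h=(a_{r_1},a_{r_2})$, where $a_r=\operatorname{diag}(e^r,e^{-r})$. It acts on the hyperbolic planes $(x_1,x_4)$ and $(x_2,x_3)$ by boosts of parameters $r_1-r_2$ and $r_1+r_2$. Put $c_1=\cosh(r_1-r_2)$ and $c_2=\cosh(r_1+r_2)$. The real parts of $w$ and $s$ belong to the first plane, and their imaginary parts to the second.

Decompose $\Phi$ by its bidegree in the real and imaginary parts. The bidegrees are $(n,n-2)$, $(n-1,n-1)$ and $(n-2,n)$. The square norms are in the ratio $1:2:1$, as for $w_1^2$, because $\Delta_+$ is invariant under the group $\mathrm{SU}(2)$ mixing $w$ and $\bar w$.

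No index occurs in $\Phi$ both in a variable $w,\bar w$ and in a variable $s,\bar s$. Hence a piece of bidegree $(k_1,k_2)$ is a lowest weight vector, of weights $n+k_1$ and $n+k_2$, for the two copies of $\mathfrak{su}(1,1)$ that contain the boosts. Its normalized matrix coefficient is $c_1^{-n-k_1}c_2^{-n-k_2}$. Distinct pieces remain orthogonal under $h$. Therefore
\[
\frac{\la h\Phi,\Phi\ra}{\|\Phi\|^2}=\frac{(c_1+c_2)^2}{4(c_1c_2)^{2n}}=\frac{u_1u_2}{(u_1+u_2-1)^{2n}},\qquad u_k=\cosh^2r_k .
\]
The normalized matrix coefficient of $\phi_1$ is $(u_1u_2)^{-1}$, and the measure is $(4\pi)^2du_1\,du_2$ on $[1,\infty)^2$. The formula follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{norm}]
Since $n\geq3$, the product of the local integrals converges absolutely. It is a positive rational multiple of
\[
\frac{\pi^2L^{(N)}(f^v\otimes g^v,n)}{\zeta(2n)\zeta(2n-2)} .
\]
Euler's formula for the even zeta values completes the proof.
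\end{proof}

\subsection{Proof of the main theorem}
Choose one group $\Gamma$ for both $\psi$ and $\psi^\sigma$. Extend $\{\ ,\ \}$ from $\mathbf H_!$ to a rational alternating form on $\mathbf H$. Write the elements of Theorem~\ref{regulator} as
\[
\xi(\psi)=\sum_a\alpha_a\otimes\xi_a,\qquad\xi(\psi^\sigma)=\sum_b\alpha_b'\otimes\xi_b',
\]
and put
\[
z_0=\sum_{a,b}\{\alpha_a,\alpha'_b\}\,\xi_a\wedge\xi_b' .
\]
Write $(\bigwedge^2r)(z_0)=\mathsf R\,\mathbf b$ with $\mathsf R\in E\otimes\R$. We fix $v$ and pair both sides with $\eta_1\wedge\eta_2$.

By Theorem~\ref{regulator}, the left side gives $(2\pi i)^{2n}$ times
\[
\{\theta(\psi,\eta_1),\theta(\psi^\sigma,\eta_2)\}-\{\theta(\psi,\eta_2),\theta(\psi^\sigma,\eta_1)\}.
\]
The form is alternating. So, by Proposition~\ref{inner}, this difference equals
\[
C\bigl(\|\theta(\Phi\otimes\psi,\phi_1)\|^2+\|\theta(\Phi\otimes\psi^\sigma,\phi_1)\|^2\bigr).
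\]
By Proposition~\ref{norm}, it lies in $\Q(i)^\times\pi^{4-4n}\,\mathcal P\,L^{(N)}(f^v\otimes g^v,n)$.

For the right side, write $\omega_f=a_fe_f^++b_fe_f^-$. Then $\overline\omega_f=a_fe_f^+-b_fe_f^-$, and similarly for $g$. So $\mathcal P=4a_fb_fa_gb_g$, and the pairing of $e_f^+e_g^+\wedge e_f^-e_g^-$ with $\eta_1\wedge\eta_2$ is $\pm\mathcal P/2$. Hence the right side gives $\pm(2\pi i)^{2n-2}\mathsf R_v\mathcal P/2$.

Comparing the two, we obtain
\[
\mathsf R_v=C''(2\pi i)^{6-4n}L^{(N)}(f^v\otimes g^v,n)
\]
with $C''\in\Q(i)^\times$ independent of $v$. Since $\mathsf R_v$ is real, $C''$ is rational. The omitted Euler factors lie in $E^\times$. A suitable $E$-multiple $z$ of $z_0$ therefore satisfies the formula of Theorem~\ref{main}. As $L(f\otimes g,n)$ is invertible in $E\otimes\R$, the image of $r$ spans $\mathcal D$. \qed

\end{document}
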